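\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\sigma}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Nat}{{\mathbb N}}
\newcommand{\Ak}{{\mathcal A}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Gk}{{\mathcal G}}
\newcommand{\Nk}{{\mathcal N}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Leb}{{\rm Leb}}

\begin{document}

\title[Near-Critical Bernoulli Convolutions]{Near-Critical Bernoulli Convolutions, and Branching Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bernoulli convolution with parameter $\lam=1/2$ is Lebesgue measure. We determine the scaling limit of the densities as $\lam\downarrow1/2$, and more generally for equicontractive self-similar measures close to a tiling of the interval. For most contraction ratios, the tree of expansions of a typical point converges to a branching Brownian motion, and the density converges to the limit of its additive martingale. In particular, (1) the values of the Bernoulli density become exponentially distributed, and along no sequence of parameters do they fluctuate less; (2) for biased coins the limit law is given by a Fisher--KPP travelling wave; (3) a self-similar set with small overlaps of total length $O$ and gaps of total length $G$ typically has measure close to $1-G/O$; (4) the support of the branching random walk with steps $\lam^n$ typically has measure asymptotic to $4(2\lam-1)$ times the mean conductance of the Yule tree.
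\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $m\ge2$, $\Ak=\{0,\ldots,m-1\}$ and $I=[0,1]$. Given digits $0=d_0<\cdots<d_{m-1}=1$, a ratio $\lam\in(0,1)$ and a probability vector $(p_i)$, put $F_i(x)=\lam x+(1-\lam)d_i$. The \emph{self-similar set} $K$ and the \emph{self-similar measure} $\nu$ are determined by
$$K=\bigcup_iF_i(K),\qquad \nu=\sum_ip_i\,F_i\nu,$$
where $F_i\nu$ is the image measure. For a word $w$ let $F_w=F_{w_1}\circ\cdots\circ F_{w_n}$, $I_w=F_w(I)$ and $p_w=p_{w_1}\cdots p_{w_n}$. The \emph{tree of expansions} of $x\in I$ is
$$\Tk_x=\{w\in\Ak^*:\ x\in I_w\}.$$
Let $f$ be the density of the absolutely continuous part of $\nu$, so that $f=0$ when $\nu$ is singular. We regard $f(x)$ and $\Tk_x$ as random objects on $I$ equipped with Lebesgue measure, which is denoted by $|\cdot|$. The case $m=2$, $p_0=p_1=\frac12$ is the Bernoulli convolution $\nu_\lam$, with density $f_\lam$.

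Much is known about the existence of $f_\lam$. Erd\H{o}s \cite{Erd} proved singularity when $1/\lam\in(1,2)$ is Pisot, and Solomyak \cite{Sol} obtained an $L^2$ density for a.e.\ $\lam>\frac12$. Shmerkin \cite{Shm}, building on Hochman \cite{Hoch}, reduced the exceptional set to dimension zero. Biased coins were treated by Peres and Solomyak \cite{PeSo}. In 2026 the exact overlaps conjecture was proved on the line \cite{KK,OA1}, singular non-Pisot parameters were found \cite{OA2}, and absolute continuity was characterized by entropy for algebraic non-Salem parameters (see \cite{CFMZ} and the concurrent work cited there).

These theorems do not say what values the density takes. Bandt \cite{Bandt} observed numerically that $\nu_\lam$ looks chaotic as $\lam\downarrow\frac12$ for all parameters, Pisot or not, although it converges weakly to Lebesgue measure. Our first result identifies the limit.

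\begin{theorem}\label{th-bern}
{\bf (i)} There is a set $\Lambda\subset(\frac12,1)$, of one-sided Lebesgue density one at $\frac12$, such that
$$\lim_{\Lambda\ni\lam\to1/2}|\{x\in I:\ f_\lam(x)>y\}|=e^{-y}\quad\mbox{for all }y\ge0.$$

{\bf (ii)} With no restriction on the parameter,
$$\liminf_{\lam\downarrow1/2}\int_I(y-f_\lam)^+\,dx\ \ge\ y-1+e^{-y}\quad\mbox{for all }y\ge0.$$
\end{theorem}

The right-hand side in (ii) is the value for the exponential law, which is therefore the least possible limit in the convex order. With $y=1$ we get $\sup_E|\nu_\lam(E)-|E||\ge1/e-o(1)$, with asymptotic equality on $\Lambda$. Integrating (ii) in $y$ gives $\liminf\|f_\lam\|_q^q\ge\Gamma(q+1)$ for $q>1$ along absolutely continuous parameters. Part (i) needs an exceptional set, since Pisot numbers accumulate at $2$.

The exponential law comes from a branching process. To describe it in general, we perturb the tiling of $I$ by $m$ equal intervals. Fix real vectors $(\gamma_i)_{i=1}^{m-1}$ and $(\zeta_i)_{i=0}^{m-1}$, each with sum zero, and put $\sig^2=\frac1m\sum\zeta_i^2$. For $t>0$ and small $\eps>0$ let
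\begin{equation}\label{family}
m\lam=1+\eps t,\qquad d_i-d_{i-1}=\frac1{m-1}+\eps\gamma_i,\qquad mp_i=1+\sqrt\eps\,\zeta_i .
\end{equation}
Let $O$ and $G$ be the total lengths of the overlaps and of the gaps between the intervals $I_0,\ldots,I_{m-1}$. As $\eps\to0$ we have $O/\eps\to b_+$ and $G/\eps\to b_-$, where
$$b_\pm=\sum_{i=1}^{m-1}\Bigl(\frac t{m-1}-\frac{m-1}m\gamma_i\Bigr)^\pm,\qquad b_+-b_-=t.$$

Consider the \emph{branching Brownian motion} (BBM) which starts with one individual at $0$, and in which each individual diffuses with variance $\sig^2$ per unit time, splits in two at rate $b_+$ and dies at rate $b_-$. If $B_w(T)$ are the positions at time $T$, then
$$W_T=\sum_w\exp\bigl(B_w(T)-(t+\sig^2/2)T\bigr)$$
is a nonnegative martingale. Denote its limit by $W$.

To compare this with $\Tk_x$, cut $\Tk_x$ at level $\lfloor T/\eps\rfloor$ and call its maximal non-branching paths \emph{individuals}. An individual $e$ with letters $a_1,\ldots,a_j$ has lifetime $\ell_e=\eps j$ and displacement $B_e=\sqrt\eps(\zeta_{a_1}+\cdots+\zeta_{a_j})$. Convergence of trees refers to the finite plane tree of individuals, the set of those alive at the last level, and the numbers $\ell_e,B_e$. We say that a convergence as $\eps\to0$ holds \emph{for most $t$} if it holds in Lebesgue measure on every compact interval of values of $t$. Distributions are compared in the Prokhorov metric.

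\begin{theorem}\label{th-main}
For the family (\ref{family}) the following hold as $\eps\to0$, for most $t>0$.

{\bf (i)} For every $T$, the tree $\Tk_x$ cut at level $\lfloor T/\eps\rfloor$ converges in distribution to the BBM run up to time $T$.

{\bf (ii)} The density $f$ converges in distribution to $W$.

{\bf (iii)} $|K|\to1-b_-/b_+$.
\end{theorem}

The law of $W$ is classical, see \cite[Ch.\,III]{AN} and \cite{McK,Nev}. It gives the following.

\begin{corollary}\label{cor-main}
For most $t$:

{\bf (i)} If the weights are equal, then $|\{f>y\}|\to\rho e^{-\rho y}$ for $y>0$, where $\rho=1-b_-/b_+$.

{\bf (ii)} For the Bernoulli convolution with $\lam=\frac12(1+\eps t)$ and $p_1=\frac12(1+\sig\sqrt\eps)$, where $0<\sig^2<2t$, we have $\int_I\exp(-e^{-y}f)\,dx\to\phi(y)$, where $\phi$ is the Fisher--KPP travelling wave
$$\tfrac{\sig^2}2\phi''+\bigl(t+\tfrac{\sig^2}2\bigr)\phi'+t(\phi^2-\phi)=0,\qquad\phi(-\infty)=0,\quad1-\phi(y)\sim e^{-y}\ \ (y\to\infty).$$
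\end{corollary}

\noindent{\bf Remarks.} 1. For the digits $\{0,\frac12+\eps\gamma,1\}$ and $\lam=\frac13(1+\eps t)$, Theorem~\ref{th-main}(iii) reads $|K|\to\min\{1,\,6t/(3t+4|\gamma|)\}$.

2. The variable $W$ is nondegenerate exactly when $t>\sig^2/2$, and then lies in $L^q$, $q>1$, exactly when $t>q\sig^2/2$. These are the first order forms of the thresholds $-\sum p_i\log p_i>\log(1/\lam)$ and $\sum p_i^q<\lam^{q-1}$ of \cite{PeSo}. Theorem~\ref{th-main} covers the whole absolutely continuous phase, including the part where $f\notin L^2$.

3. The size of $\Tk_x$ and its relation to $\nu_\lam$ were studied for fixed $\lam$ by Feng and Sidorov \cite{FS} and Kempton \cite{Kem}. For random fractals the cylinders over a point form a branching process by construction, see e.g.\ \cite{DSSS}. Here the single number $x$ drives all the branches, and their independence has to be proved.

\smallskip

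We now turn to the branching random walk of Benjamini, Gurel-Gurevich and Solomyak \cite{BGS}. Label the non-root vertices of the binary tree independently by $0$ or $1$, a left child receiving $1$ with probability $p$ and a right child with probability $1-p$. With $m=2$, let $S(n)$ be the union of the intervals $I_w$ over the words $w$ of length $n$ which are read along a path from the root, and let $S=\bigcap_nS(n)$. For $p=\frac12$ this is the support of the random measure of \cite{BGS}, up to the scaling factor $\lam/(1-\lam)$. The family with general $p$ was proposed by K.~Simon, and its behavior as $p\to0$ is asked about in \cite[Section 5]{BGS}. We find $|S|$ asymptotically when $\lam\downarrow\frac12$, in all regimes of $p$.

The \emph{Yule tree} is the family tree of individuals which split at rate $1$ and never die. Fix $\alpha\in[0,1]$, and assign values $z_w\in[0,1/\alpha]$ to the individuals alive at time $T$. Propagate them to the root by the rules
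\begin{equation}\label{rules}
v\mapsto\bigl(v^{-1}+(1-\alpha)\ell\bigr)^{-1},\qquad(v_0,v_1)\mapsto v_0+v_1-\alpha v_0v_1,
\end{equation}
the first along an edge of length $\ell$ and the second at a branch point. Call the result $V_T[z]$. The variables $V_T=V_T[1/\alpha]$ decrease to a limit $V$, and we put $c(\alpha)=\E V$. We shall see that $0<c(\alpha)<\infty$. Clearly $c(1)=1$. For $\alpha=0$ the rules are the series and parallel laws, so $c(0)$ is the mean effective conductance of the Yule tree.

\begin{theorem}\label{th-brw}
Let $\lam=\frac12(1+\eps t)$, and let $p=p(\eps)$ satisfy $p(1-p)/\eps\to\kappa\in[0,\infty]$. Put
$$\alpha_\eps=\frac{2\lam-1}{2\lam-1+p(1-p)},\qquad\alpha=\frac t{t+\kappa}.$$
Then $\E\bigl||S|/\alpha_\eps-c(\alpha)\bigr|\to0$ for most $t$. In particular, for $p=\frac12$ we have $|S|/(2\lam-1)\to4c(0)$ in probability as $\lam\downarrow\frac12$ along a set of density one.
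\end{theorem}

Thus the passage from the deterministic to the random model takes place at $p\asymp2\lam-1$.

All these results are asymptotic. They do not decide absolute continuity for any individual parameter, nor the question from \cite{BGS} of when $S$ contains an interval.

In Section 2 we reduce the independence of all branches of $\Tk_x$ to two conditions on \emph{pairs} of branches. This matters because one parameter $\lam$ can only be expected to decouple two branches at a time. In Section 3 we check the conditions by the transversality method of \cite{PoSi,Sol,PeSo}, and pass from finite levels to the density. Sections 4 and 5 contain the proofs of Theorems~\ref{th-bern}(ii) and \ref{th-brw}.

\section{The tree of expansions}

Fix $T>0$ and an interval $[t_0,t_1]\subset(0,\infty)$ containing $t$, and let $\eps$ be small. Constants $C,c>0$ may depend on all fixed data, but not on $\eps$ or $t$. Put $n=\lfloor T/\eps\rfloor$, and note that $1\le(m\lam)^j\le C$ for $j\le2n$. Write
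$$N_j=\sum_{|w|=j}\one_{I_w},\qquad f_j=\sum_{|w|=j}p_w\lam^{-j}\one_{I_w}.$$
Let $D^+$ and $D^-$ be the unions of the first level overlaps and gaps. For a.e.\ $x$, a vertex $w\in\Tk_x$ has two children if $x\in F_w(D^+)$, none if $x\in F_w(D^-)$, and one otherwise. Let $D^*$ be a $C\eps$-neighborhood of $\{\frac1m,\ldots,\frac{m-1}m\}$ which contains $D^-$ and all the sets $I_{i-1}\cap I_i$, for every $t\in[t_0,t_1]$.

\begin{lemma}\label{lem-geom}
There is an integer $r=r(\eps)$ with $m^{-r}\asymp\eps$ such that:

{\bf (i)} If $u_1<v_1$ and $I_u\cap I_v\ne\emptyset$, then $v_1=u_1+1$, and $u_j=m-1$, $v_j=0$ for $2\le j\le r+1$, as far as these letters are defined.

{\bf (ii)} If $u$ is nonempty and $F_u(D^*)$ meets $D^*$, then $|u|>r$ and $u_2=\cdots=u_{r+1}\in\{0,m-1\}$.

{\bf (iii)} $N_{jr}\le2^j$ for all $j$.
\end{lemma}

\begin{proof}
A point of $D^*\cap I_i$ is within $C\eps$ of an endpoint of $I_i$. If a word $u'$ starts with $j$ zeros followed by a different letter, then $F_{u'}\ge cm^{-j}$ on $I$. If $u'=0^j$, the same bound holds on $D^*$. The corresponding statements hold at the endpoint $1$. This proves (i) and (ii), with $r$ the largest integer such that $m^{-r}\ge C_1\eps$, for a large constant $C_1$. By (i), two distinct words of length $r$ whose intervals meet are lexicographically consecutive. Hence $N_r\le2$, and (iii) follows by iteration.
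\end{proof}

Define $\Sk\omega=\frac1m\sum_iF_i\omega$ for measures $\omega$ on $I$, and put
$$j_0=4r,\qquad L=\lfloor\eps^{-1/4}\rfloor,\qquad\delta=\eps L,\qquad\eps'=\eps\log(1/\eps).$$
Observe that $\eps'=o(\delta)$.

\begin{lemma}\label{lem-mix}
For every probability measure $\omega$ on $I$, every $j\ge j_0$ and every family of at most $2\eps^{-2}$ disjoint intervals $Q\subset I$,
$$\sum_Q\bigl|\Sk^j\omega(Q)-|Q|\bigr|\le C\eps'.$$
\end{lemma}

\begin{proof}
Replacing $\omega$ by $\Sk^{j-j_0}\omega$, we may assume $j=j_0$. A word $u$ of length $j_0$ contributes equally to $\Sk^{j_0}\omega(Q)$ and $\Sk^{j_0}\Leb(Q)$ for all $Q$, unless $I_u$ contains an endpoint of some $Q$. By Lemma~\ref{lem-geom}(iii) there are at most $64\eps^{-2}$ such words, each of weight $m^{-j_0}\le C\eps^4$. Since $\Sk$ does not increase total variation,
$\|\Sk^{j_0}\Leb-\Leb\|\le j_0\|\Sk\Leb-\Leb\|\le C\eps'$.
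\end{proof}

We divide the levels into blocks of length $L$. For $|w|=kL$ set
$$X_w^\pm=\sum_{|u|<L}\one_{F_{wu}(D^\pm)},\qquad
U_w=\sqrt\eps\sum_{j_0\le|u|<L}\ \sum_{i\in\Ak}\zeta_i\one_{I_{wui}},$$
and let $X_k=\sum_{|w|=kL}(X_w^++X_w^-)$ be the number of births and deaths in block $k$. Then $\int X_k\le C\delta$ for $k\le T/\delta$. For a word $w$ of length at least $(k+1)L$ put
$$U_k(w)=\sqrt\eps\sum_{j=kL+j_0+1}^{(k+1)L}\zeta_{w_j}.$$
If $w\in\Tk_x$ has length $kL$ and $X_w^\pm(x)=0$, then $U_w(x)=U_k(w')$, where $w'$ is the only descendant of $w$ at level $(k+1)L$.

Let $\Fk_k$ be generated by the intervals $I_w$, $|w|\le kL$, together with the dyadic partition of $I$ whose mesh lies in $(\frac12\eps^2\lam^{kL},\eps^2\lam^{kL}]$. These $\sigma$-algebras increase. Let $\Gk_k$ be the union of the open dyadic cells which contain no endpoint of an interval $I_w$, $|w|=kL$. An endpoint at a lower level is also an endpoint at level $kL$, so these cells are atoms of $\Fk_k$, up to null sets.

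\begin{lemma}\label{lem-block}
For $k\le T/\delta$ we have $|I\setminus\Gk_k|\le C\eps^2$ and
$$\sum_{|w|=kL}\int_{\Gk_k}\Bigl(\bigl|\E(X_w^\pm|\Fk_k)-L|D^\pm|\one_{I_w}\bigr|+\bigl|\E(U_w|\Fk_k)\bigr|\Bigr)dx\le C\eps'.$$
\end{lemma}

\begin{proof}
There are at most $2m^{kL}$ endpoints, which gives the first claim. Let $\omega_E$ be normalized Lebesgue measure on a set $E$, and identify measures with their densities. Then
$$X_w^\pm\circ F_w=|D^\pm|\sum_{j<L}(m\lam)^j\Sk^j\omega_{D^\pm},\qquad
U_w\circ F_w=\sqrt\eps\,\lam\sum_{j_0\le j<L}(m\lam)^j\sum_i\zeta_i\Sk^j\omega_{I_i}.$$
Apply Lemma~\ref{lem-mix} to the preimages under $F_w$ of the cells of $\Gk_k$ inside $I_w$. Since $(m\lam)^j=1+O(\delta)$ and $\sum\zeta_i=0$, the term of $w$ is at most
$$C\lam^{kL}\bigl(\eps j_0+\eps L(\eps'+\delta)+\sqrt\eps L\eps'\bigr)\le C\lam^{kL}\eps'.$$
Now sum over $w$.
\end{proof}

A single branch is easy to control. If $\mathcal E$ is a set of words of length at most $n$, then by considering its minimal elements,
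$$|\{x:\ \Tk_x\cap\mathcal E\ne\emptyset\}|\le C\,\Prob(\mbox{a uniform random sequence has a prefix in }\mathcal E).$$
By Kolmogorov's maximal inequality, the three quantities
\begin{equation}\label{one}
\sum_kU_k(w)^2-\sig^2\eps|w|,\qquad
\sqrt\eps\sum_j\zeta_{w_j}-\sum_kU_k(w),\qquad
\eps\sum_j\zeta_{w_j}^2-\sig^2\eps|w|
\end{equation}
therefore tend to zero in measure, uniformly over $w\in\Tk_x$ with $|w|\le n$. Here $k$ runs over the complete blocks of $w$. The relevant variances are $O(\delta)$, $O(j_0/L)$ and $O(\eps)$, and an incomplete block contributes $O(\eps^{1/4})$.

For distinct words $w,w'$ of equal length let $[w,w']=\sum_kU_k(w)U_k(w')$, summed over the complete blocks such that $kL$ exceeds the length of their common prefix. Our two conditions on pairs are
\begin{align}
&\sum_{k<T/\delta}\int_IX_k(X_k-1)\,dx\to0,\label{A1}\\
&\max\{|[w,w']|:\ w\ne w'\in\Tk_x,\ |w|=|w'|\le n\}\to0\quad\mbox{in measure},\label{A2}
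\end{align}
where an empty maximum is zero.

\begin{proposition}\label{prop-tree}
Fix $t$, and suppose that (\ref{A1}) and (\ref{A2}) hold along a sequence $\eps\to0$. Then along this sequence $\Tk_x$, cut at level $n$, converges in distribution to the BBM up to time $T$, and $f_n$ converges in distribution to $W_T$.
\end{proposition}

\begin{proof}
We use the product from McLeish's proof of the martingale central limit theorem \cite{McL}. The last incomplete block may be ignored, so let $n=k_1L$.

Define the record $\xi_k$ of block $k$ as follows. It is $0$ if $X_k=0$. It is $(j,\pm)$ if $X_k=X_w^\pm=1$, where $w$ is the $j$-th word of length $kL$ in $\Tk_x$. It is $*$ if $X_k\ge2$. Fix $R$, and call a history $h=(\xi_0,\ldots,\xi_{k-1})$ \emph{regular} if it has no $*$ and at most $R$ nonzero entries. A regular history determines the plane tree of individuals up to level $kL$, their lifetimes up to $O(\delta)$, and the number $N(h)\le R+1$ of those alive. Put
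$$q(h,(j,\pm))=L|D^\pm|\quad(j\le N(h)),\qquad q(h,0)=1-N(h)L(|D^+|+|D^-|).$$
Since $L|D^\pm|=\delta(b_\pm+o(1))$, the chain with these transition probabilities and time step $\delta$ converges to the birth and death process with rates $b_\pm$.

Name the individuals by their positions in the plane tree, and fix bounded real numbers $\theta_e$ indexed by the names. Where the history before block $k$ is regular, let
$$Y_k=\sum_{w\in\Tk_x,\,|w|=kL}\theta_{e(w)}U_w,\qquad\Pi_k=\prod_{j<k}(1+{\rm i}Y_j),$$
with $e(w)$ the individual through $w$. We have $|Y_k|\le C\eps^{1/4}(1+X_k)$. Over the blocks in which two individuals coexist, the sum of the products of their $U$'s is a difference of two brackets $[w,w']$, up to $O(\eps^{1/2})$. Thus (\ref{one}) and (\ref{A2}) give
\begin{equation}\label{qv}
\sum_{j<k}Y_j=\sum_e\theta_eB_e+o(1),\qquad\sum_{j<k}Y_j^2=\sig^2\sum_e\theta_e^2\ell_e+o(1).
\end{equation}
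Here $B_e,\ell_e$ refer to the tree cut at level $kL$, and the errors tend to zero in measure, uniformly over the $k\le k_1$ with regular history.

Put $R'=1+\sig^2(R+1)T\sup\theta_e^2$. For a regular $h$ of length $k$, let $\rho_k(h)$ be the integral of $\Pi_k$ over the set where the history is $h$ and $\sum_{j<k}Y_j^2\le R'$. This set and $\Pi_k$ are $\Fk_k$-measurable, and $|\Pi_k|\le e^{R'/2}$ there. Up to errors of size $C(X_k(X_k-1)+\eps^{1/4}X_k)$,
$$(1+{\rm i}Y_k)\one_{\{\xi_k=(j,\pm)\}}=X_w^\pm,\qquad(1+{\rm i}Y_k)\one_{\{\xi_k=0\}}=1-X_k+{\rm i}Y_k,$$
and the left-hand sides are bounded. Conditioning on $\Fk_k$ and using Lemma~\ref{lem-block}, we get
$$\sum_{h\xi\ \rm regular}|\rho_{k+1}(h\xi)-\rho_k(h)q(h,\xi)|\le C\Bigl(\eps'+\int X_k(X_k-1)+|E_k|\Bigr).$$
Here $E_k$ is the set where the history is regular through block $k$ and $\sum_{j\le k}Y_j^2$ exceeds $R'$ for the first time. These sets are disjoint, and $\sum_k|E_k|\to0$ by (\ref{qv}). Sum over $k<k_1$. Since $q$ is a Markov kernel, $\eps'=o(\delta)$ and (\ref{A1}) holds,
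\begin{equation}\label{tv}
\sum_{h\ \rm regular}|\rho_{k_1}(h)-q(h)|\to0,
\end{equation}
where $q(h)$ is the probability of $h$ for the chain.

Taking $\theta=0$ shows that the history is regular outside a set whose measure is small for large $R$. For general $\theta$, (\ref{qv}) gives
$$\Pi_{k_1}=\exp\Bigl({\rm i}\sum_e\theta_eB_e+\frac{\sig^2}2\sum_e\theta_e^2\ell_e+o(1)\Bigr)$$
on the regular set. Let $g$ be a bounded continuous function of the tree and the lifetimes. Test (\ref{tv}) against $g\exp(-\frac{\sig^2}2\sum\theta_e^2\ell_e)$ and let $R\to\infty$. We obtain
$$\int_Ig\,e^{{\rm i}\sum\theta_eB_e}\,dx\to\E\bigl(g\,e^{-\frac{\sig^2}2\sum\theta_e^2\ell_e}\bigr),$$
the expectation being for the birth and death process. This is the first assertion. The second follows from it, from (\ref{one}), and from
$$\log(p_w\lam^{-n})=\sqrt\eps\sum_j\zeta_{w_j}-\frac\eps2\sum_j\zeta_{w_j}^2-tT+o(1).\qedhere$$
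\end{proof}

\section{Averaging over the contraction ratio}

In this section we complete the proof of Theorem~\ref{th-main}. For fixed $\eps$, the digits and weights do not depend on $t$. As $t$ runs over $[t_0,t_1]$, the ratio $\lam$ runs over an interval $J$ with $|J|\asymp\eps$. Let $\lam_0$ be its left endpoint, and write $\langle\cdot\rangle$ for the average over $J$.

Call a pair of words $(u,v)$ \emph{admissible} if $|u|,|v|>r$ and, possibly after exchanging them, their first $r+1$ letters are as in Lemma~\ref{lem-geom}(i). Two independent random sequences start with an admissible pair with probability at most $C\eps^2$. This holds for uniform letters, and also for the weights $p_i$, since $(1+C\sqrt\eps)^r\to1$.

By a \emph{tail} we mean a sequence $a\in\Ak^\Nat$ or a point $a\in I$. Put $\pi_\lam(a)=(1-\lam)\sum_jd_{a_j}\lam^{j-1}$ in the first case and $\pi_\lam(a)=a$ in the second.

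\begin{lemma}\label{lem-trans}
Let $(u,v)$ be admissible with $u_1<v_1$, let $a,a'$ be tails, and let $\Delta(\lam)=F_u(\pi_\lam a)-F_v(\pi_\lam a')$. Then $\Delta'=\frac m{m-1}+o(1)$ on $J$, uniformly in $u,v,a,a'$. In particular $\Delta'\ge1$.
\end{lemma}

\begin{proof}
With $i=v_1$ we have $\Delta=\lam-(1-\lam)(d_i-d_{i-1})-\lam^{r+1}h(\lam)$, where $h$ is a power series with uniformly bounded coefficients. It remains to differentiate.
\end{proof}

Two intervals whose centers move apart at speed at least $1$ can meet only for a time comparable to the greater length. So if $(u,v)$ is admissible, $|zu|,|zv|\le2n$, and $E$ is $I$ or $D^*$, then
\begin{equation}\label{pair}
\int_J|F_{zu}(E)\cap F_{zv}(E)|\,d\lam\le C|E|^2m^{-|z|-|u|-|v|}.
\end{equation}

\begin{lemma}\label{lem-A}
Conditions (\ref{A1}) and (\ref{A2}) hold for most $t$.
\end{lemma}

\begin{proof}
The sum in (\ref{A1}) is at most $\sum|F_w(D^*)\cap F_{w'}(D^*)|$, over pairs of distinct words whose lengths are at most $2n$ and differ by less than $L$.

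First let $w'=wu$. By Lemma~\ref{lem-geom}(ii), only $C\eps m^{|u|}$ words $u$ of a given length contribute, and each contributes at most $C\eps m^{-|w|-|u|}$. So each choice of $|w|,|u|$ gives $C\eps^2$, and the total is at most $CnL\eps^2\le C\delta$.

Next let $w=zu$ and $w'=zv$ with $u_1\ne v_1$. By both parts (i) and (ii) of that lemma, only admissible $(u,v)$ contribute. By (\ref{pair}), each choice of $|z|,|u|,|v|$ gives at most $C\eps^4$ after integration over $J$. There are at most $Cn^2L$ choices, so the average is at most $Cn^2L\eps^3\le C\delta$. This proves the claim for (\ref{A1}).

For (\ref{A2}) fix $\tau>0$ and $z$, and consider the minimal admissible pairs $(u,v)$ of equal length with $|zu|\le n$ and $|[zu,zv]|>\tau$. The first $r+1$ letters of $u$ and $v$ do not enter the bracket, since $j_0>r$. When the remaining letters are independent and uniform, the bracket is a martingale with variance at most $(T/\delta)(\sig^2\delta)^2$. Doob's inequality gives $\sum m^{-|u|-|v|}\le C\eps^2\delta/\tau^2$. Apply (\ref{pair}) with $E=I$ and sum over $z$. The measure of the set where the maximum in (\ref{A2}) exceeds $\tau$ then has average at most $C\delta/\tau^2$.
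\end{proof}

Convergence of finite trees says nothing yet about $\nu$, which might become singular at much finer scales. The next proposition excludes this for most $t$.

\begin{proposition}\label{prop-tail}
Let $t_0>\sig^2/2$. Then, in the total variation norm,
$$\lim_{T\to\infty}\limsup_{\eps\to0}\bigl\langle\|\nu-f_{\lfloor T/\eps\rfloor}\,dx\|\bigr\rangle=0.$$
If the weights are equal, then $\nu$ is absolutely continuous for a.e.\ $\lam\in J$, and $\langle\|f\|_2^2\rangle\le C$.
\end{proposition}

\begin{proof}
{\it Truncation.} Choose $q,c_0>0$ with $(1+q)\sig^2/2+c_0<t_0$, and put $\lam_*=\lam_0e^{-c_0\eps}$. For small $\eps$,
$$\sum_ip_i^{1+q}=m^{-q}\bigl(1+\tfrac12q(1+q)\sig^2\eps+o(\eps)\bigr)\le\lam_*^q.$$
Thus $(p_{a|l}\lam_*^{-l})^q$ is a supermartingale for the Bernoulli measure $P$ with weights $p_i$. Fix $A\ge1$, and let $\widetilde P$ be the restriction of $P$ to the sequences with $p_{a|l}\le A\lam_*^l$ for all $l$. Its mass is at least $1-A^{-q}$. For equal weights, $\widetilde P=P$. Put $\tilde\nu=\pi_\lam\widetilde P$. We claim that $\tilde\nu$ has a density $\tilde f$ for a.e.\ $\lam\in J$, and
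\begin{equation}\label{L2}
\langle\|\tilde f\|_2^2\rangle\le CA,
\end{equation}
with $C$ independent of $T$ and $A$.

The functions $\tilde f_M=\sum_{|w|=M}\widetilde P[w]\lam^{-M}\one_{I_w}$ converge weakly to $\tilde\nu$. Expand $\|\tilde f_M\|_2^2$ as a sum over pairs of words. The pairs with a common prefix of length $M-r$ contribute at most $A\lam_*^{M-r}\lam_0^{-M}$, which tends to zero as $M\to\infty$. Any other contributing pair is $(zu,zv)$ with $(u,v)$ admissible. By Lemma~\ref{lem-trans}, the set of $\lam\in J$ for which $I_u$ meets $I_v$ has diameter at most $2\bar\lam^{|u|}$, where $\bar\lam$ is its largest element. On this set $\lam^{|u|}\asymp\bar\lam^{|u|}$. Therefore
$$\int_J\lam^{-2M}|I_{zu}\cap I_{zv}|\,d\lam\le C\lam_0^{-|z|}.$$
The pairs with $|z|=l$ have total weight at most $C\eps^2A\lam_*^l$. Hence
$$\limsup_{M\to\infty}\int_J\|\tilde f_M\|_2^2\,d\lam\le CA\eps^2\sum_{l\ge0}e^{-c_0\eps l}\le CA\eps,$$
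and Fatou's lemma gives (\ref{L2}). This also proves the last assertion of the proposition.

{\it Orthogonality.} We have $\nu-f_n\,dx=\sum_{|w|=n}p_wF_w(\nu-\Leb)$. Let $\omega=\tilde\nu-\|\tilde\nu\|\Leb$ and
$$g=\sum_{|w|=n,\ p_w\le A\lam_*^n}p_wF_w\omega.$$
Then $\|\nu-f_n\,dx\|\le4A^{-q}+\|g\|_2$. Enlarge $[t_0,t_1]$ slightly, keeping the notation. Let $\chi\ge0$ be a fixed Lipschitz function of $t$, equal to $1$ on the original interval and supported in the interior of the new one. We estimate $\langle\chi\|g\|_2^2\rangle$.

The kernel $k_h(x)=h^{-1}(1-|x|/h)^+$ is positive definite, and $\|g\|_2^2$ is the limit of $\iint k_h(x-y)\,dg\,dg$ as $h\to0$. By Fatou's lemma we may integrate in $\lam$ before taking this limit. Group the words $w$ by their prefix of length $n-2r$. Within a group the intervals overlap at most $N_{2r}\le4$ times, so the pairs in a common group contribute at most
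\begin{equation}\label{diag}
4\sum_wp_w^2\lam^{-n}\|\omega\|_2^2\le4Ae^{-c_0\eps n}\|\tilde f\|_2^2.
\end{equation}

The other pairs are $(zu,zv)$ with $u_1\ne v_1$ and $|u|=|v|>2r$. For small $h$, only admissible ones contribute. Now $\omega=\pi_\lam\hat\omega$, where $\hat\omega$ is a signed measure on tails which does not depend on $\lam$, has total mass zero, and has norm at most $2$. Let $l=|z|$ and let $\Delta$ be as in Lemma~\ref{lem-trans}. As $h\to0$, boundedly in the tails $a,a'$,
$$\int_J\chi\,k_h(\lam^l\Delta(\lam))\,d\lam\ \to\ H(a,a'):=\frac{\chi(\hat\lam)\,\hat\lam^{-l}}{\Delta'(\hat\lam)},$$
where $\hat\lam$ is the zero of $\Delta$ in $J$, and $H=0$ if there is none.

Changing the tails changes $\Delta$ by $O(\lam^{2r})=O(\eps^2)$. So if $\hat\lam$ lies in the support of $\chi$ for one pair of tails, it exists for all pairs and moves by $O(\eps^2)$. Then $\chi(\hat\lam)$ changes by $O(\eps)$, the factor $\hat\lam^{-l}\le m^l$ is multiplied by $1+O(\eps)$, and $\Delta'(\hat\lam)$ changes by $o(1)$. The oscillation of $H$ is thus $o(1)m^l$. Since $\hat\omega$ has mass zero, $\iint H\,d\hat\omega\,d\hat\omega=o(1)m^l$, uniformly in the pair. After division by $|J|$, all these pairs together contribute at most
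$$o(1)\,\eps^{-1}\sum_{l\le n}\eps^2m^l\sum_{|z|=l}p_z^2=o(1)\,\eps\sum_{l\le n}(1+\sig^2\eps)^l=o(1).$$
With (\ref{L2}) and (\ref{diag}) this gives $\limsup_\eps\langle\chi\|g\|_2^2\rangle\le CA^2e^{-c_0T}$, with $C$ independent of $T$ and $A$. Let $T\to\infty$, and then $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
(i) By Lemma~\ref{lem-A}, every sequence $\eps\to0$ has a subsequence along which (\ref{A1}) and (\ref{A2}) hold for a.e.\ $t$ and all $T$. Apply Proposition~\ref{prop-tree}.

(ii) For $t>\sig^2/2$, we know that $f_n$ converges in distribution to $W_T$, that $W_T\to W$, and that $\|f-f_n\|_1\le\|\nu-f_n\,dx\|$. So Proposition~\ref{prop-tail} gives the claim. For $t<\sig^2/2$ we have $W=0$. Also
$$-\sum_ip_i\log p_i-\log(1/\lam)=\eps(t-\sig^2/2)+o(\eps)<0,$$
so $\nu$ has dimension less than one and $f=0$.

(iii) The set $K$ does not depend on the weights, so take them equal. Up to null sets, $\{f>0\}\subset K\subset\{N_n>0\}$. By (i) and (ii), $|K|$ lies asymptotically between $\Prob(W>0)$ and the probability of survival to time $T$. The first equals $1-b_-/b_+$, and the second tends to this value as $T\to\infty$.
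\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-bern}(i)]
Here $b_-=0$ and $\sig=0$, so $W$ is exponential with mean $1$. Apply Theorem~\ref{th-main}(ii) with $\eps=2^{-k}$ and $t\in[1,2]$. Convergence in measure gives subsets of $[1,2]$, with measure tending to $1$, on which the convergence is uniform. Let $\Lambda$ be the union of the corresponding sets of $\lam$.
\end{proof}

\section{The density is never flat}

This section contains the proof of Theorem~\ref{th-bern}(ii). For exceptional parameters, different branches of $\Tk_x$ may split simultaneously. We show that this can only increase the fluctuations.

\begin{proof}[Proof of Theorem~\ref{th-bern}(ii)]
Take $m=2$, equal weights, $t=1$ and $\eps=2\lam-1$. Let $\Gamma_N$ be a sum of $N$ independent exponential variables of mean $1$. By uniform approximation of $z\mapsto(y-z)^+$, it suffices to prove
\begin{equation}\label{convex}
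\liminf_{\eps\to0}\int_I\Phi(f)\,dx\ge\E\Phi(\Gamma_1)
\end{equation}
for every smooth, convex, nonincreasing $\Phi$ on $[0,\infty)$ with compact support.

Put $\phi_s(N)=\E\Phi(e^{-s}\Gamma_N)$ and $\nabla\phi_s(N)=\phi_s(N+1)-\phi_s(N)$. Convexity of $\Phi$ implies that $\nabla\phi_s(N)$ is nondecreasing in $N$. For $h(z)=\Phi(e^{-s}z)$ we have
$$\E(\Gamma_Nh'(\Gamma_N))=N\,\E h'(\Gamma_{N+1})=N\,\E\bigl(h(\Gamma_{N+1})-h(\Gamma_N)\bigr),$$
that is, $\partial_s\phi_s(N)=-N\nabla\phi_s(N)$. The functions $\phi$, $\partial_s\phi$ and $\partial_s^2\phi$ are bounded uniformly in $s$ and $N$.

There are no gaps, so $N_{(k+1)L}=N_{kL}+X_k$. With $s=(k+1)\delta$, convexity gives
$$\phi_s(N_{(k+1)L})\ge\phi_s(N_{kL})+X_k\nabla\phi_s(N_{kL}).$$
Integrate over $\Gk_k$ and use Lemma~\ref{lem-block}, where now $L|D^+|=\delta$. We get
$$\int_I\phi_s(N_{(k+1)L})\ge\int_I(\phi_s-\delta\,\partial_s\phi_s)(N_{kL})-C\eps'\ge\int_I\phi_{k\delta}(N_{kL})-C(\eps'+\delta^2).$$
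Sum over $k<k_1=\lfloor T/\delta\rfloor$, and put $n=k_1L$. This gives $\int\phi_{k_1\delta}(N_n)\ge\E\Phi(\Gamma_1)-o(1)$. Moreover $|\phi_s(N)-\Phi(e^{-s}N)|\le\|\Phi'\|_\infty e^{-s}\sqrt N$, while $\int N_n\le e^T$ and $\|e^{-k_1\delta}N_n-f_n\|_1\to0$. Hence
$$\int_I\Phi(f_n)\ge\E\Phi(\Gamma_1)-\|\Phi'\|_\infty e^{-T/2}-o(1).$$

Finally, $\nu=\Sk^j\nu$ for all $j$. Applying Lemma~\ref{lem-mix} to $\nu$ inside each $I_w$, $|w|=n$, we find
$\sum_Q|\nu(Q)-\int_Qf_n|\le C\eps'$, the sum being over the cells of $\Gk_{k_1}$. On each such cell $f_n$ is constant and $\int_Qf\le\nu(Q)$. By Jensen's inequality and monotonicity,
$$\int_I\Phi(f)\ge\sum_Q|Q|\,\Phi\bigl(\nu(Q)/|Q|\bigr)\ge\int_I\Phi(f_n)-o(1).$$
Letting $\eps\to0$ and then $T\to\infty$ proves (\ref{convex}).
\end{proof}

\section{The length of the support}

It remains to prove Theorem~\ref{th-brw}. We first show that $V$ can also be reached from below. In the Yule tree let $\Nk_T$ be the population at time $T$. For an individual $e$, let $\omega_e$ be the limit of $e^{-T}$ times the number of its descendants at time $T$. For the ancestor this is $W$, which is positive a.s. The map $z\mapsto V_T[z]$ is increasing, subadditive and $1$-Lipschitz in each coordinate. Subadditivity gives $V_1\le\Nk_1$, so $c(\alpha)\le e$.

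\begin{lemma}\label{lem-yule}
Let $V^*=\lim_{M\to\infty}\liminf_{T\to\infty}V_T[\min\{M\omega_w,1\}]$. Then $V^*=V>0$ a.s.
\end{lemma}

\begin{proof}
The sum $Q=\sum_e(1+\ell_e)\omega_e^2$ is finite a.s., since generation $k$ contributes $O((2/3)^k)$ to its mean. In particular, the truncation at $1$ has no effect for large $T$. Relative to plain addition, the rules (\ref{rules}) lose at most $\ell v^2$ along an edge and $v_0v_1$ at a branch point. Thus $V^*\ge MW-M^2Q$ for every $M>0$, and so $V^*>0$.

Clearly $V^*\le V$. Also $V^*\ge V_T[V_w^*]$, where the $V_w^*$ are the independent copies of $V^*$ built from the subtrees after time $T$. It is therefore enough to show that $V_T-V_T[V^*_w]\to0$ in probability.

For $\alpha>0$, start one particle at the root. Along the edges let each particle split and die, both at rate $(1-\alpha)/\alpha$. At a branch point, copy all particles to both edges. For $\alpha=0$, run instead the Feller diffusion $dZ=\sqrt{2Z}\,dB$ from mass $1$, again copied at branch points. Let $Z_w$ be the amounts present at time $T$, and let $Z(T)$ be their sum. The rules (\ref{rules}) are the recursions for the generating functions of these processes. That is, conditionally on the Yule tree,
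$$\E\prod_w\psi(z_w)^{Z_w}=\psi(V_T[z]),\qquad
\psi(z)=\begin{cases}1-\alpha z,&\alpha>0,\\ e^{-z},&\alpha=0.\end{cases}$$
In particular, $\psi(V_T)$ is the conditional probability that $Z(T)=0$. Put $\Psi(y)=\E(\psi(V^*)^y)$, which tends to zero as $y\to\infty$. By H\"older's inequality,
\begin{equation}\label{hold}
0\le\E\bigl(\psi(V_T[V_w^*])-\psi(V_T)\bigr)\le\E\bigl(\Psi(Z(T));\,Z(T)>0\bigr).
\end{equation}

We claim that $\Prob(0<Z(T)\le A)\to0$ for every $A$. For $\alpha=1$ this holds because $Z(T)=\Nk_T\to\infty$. For $\alpha<1$, Jensen's inequality shows that extinction by time $T+1$ has conditional probability at least $\psi(\E V_1)^{Z(T)}$ given the past, and $\psi(\E V_1)>0$. The probability that extinction occurs during $(T,T+1]$ tends to zero, which proves the claim. So the right-hand side of (\ref{hold}) tends to zero. Since $V_T\le V_1<\infty$ for $T\ge1$, the lemma follows.
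\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-brw}]
Write $\eta=2\lam-1$ and $s=p(1-p)$, so that $\alpha_\eps s=(1-\alpha_\eps)\eta$. Let $f=f_\lam$. As in Section 3, we may pass to a subsequence along which the trees converge for a.e.\ $t$ and all $T$. When $1/\eta$ levels count as one unit of time, the limit is the Yule tree.

{\it The recursion.} Let $u(x)=\Prob(x\in S)$, so that $\E|S|=\int u$. Conditioning on the first two labels gives $u(x)=H(u(F_0^{-1}x),u(F_1^{-1}x))$, where
\begin{align*}
H(u_0,u_1)&=1-\bigl(1-(1-p)u_0-pu_1\bigr)\bigl(1-pu_0-(1-p)u_1\bigr)\\
&=u_0+u_1-u_0u_1-s(u_0-u_1)^2.
\end{align*}
The partial derivatives of $H$ on $[0,1]^2$ lie in $[0,1]$. Since $u=0$ outside $I$, this is a recursion along $\Tk_x$. Put $n=\lfloor T/\eta\rfloor$. Start the recursion from values $\alpha_\eps z_w\in[0,1]$ at level $n$ of $\Tk_x$, and write $\alpha_\eps v_n[z]$ for the value at the root.

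At a vertex with one child the recursion is $u\mapsto u-su^2$, which increases $1/u$ by $s/(1-su)$. After $j$ such steps $su\le1/j$. Hence $j$ consecutive steps increase $1/u$ by an amount between $js$ and $js+Cs\log(j+1)$. If $\eta j\to\ell>0$, then for $v=u/\alpha_\eps$ this converges to the first rule in (\ref{rules}), and the output is bounded. At a branch point the recursion for $v$ is
$$v_0+v_1-\alpha_\eps v_0v_1-\alpha_\eps s(v_0-v_1)^2,$$
which converges to the second rule because $\alpha_\eps s\le\eta$. So $v_n[z]$ converges in distribution to $V_T[z]$ whenever the tree and the values $z_w$ converge jointly.

{\it Upper bound.} We have $u/\alpha_\eps\le v_n[1/\alpha_\eps]=\Prob(x\in S(n))/\alpha_\eps$. Let $T\ge1$ and $n_1=\lfloor1/\eta\rfloor$. By the estimate just made, a given word of length $n_1$ is read with probability at most $1/(1+n_1s)\le2\alpha_\eps$. Therefore $v_n[1/\alpha_\eps]\le2N_{n_1}$, and in particular $\E|S|\le2e\alpha_\eps$. The functions $N_{n_1}$ converge in distribution to $\Nk_1$, and their means converge to $\E\Nk_1=e$, so they are uniformly integrable. Hence $\limsup\E|S|/\alpha_\eps\le\E V_T$, which tends to $c(\alpha)$ as $T\to\infty$.

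{\it Lower bound.} Let $Z_w$ now be the number of vertices of the labelled tree at which $w$ is read, so that $\E Z_w=1$. For a.e.\ $x$,
$$h_j(x)=(1+\eta)^{-j}\sum_{|w|=j}Z_wf(F_w^{-1}x)$$
is a martingale with mean $f(x)$, which vanishes unless $x\in S(j)$. By independence of the labels,
\begin{align*}
\int\E(h_{j+1}-h_j)^2&=\frac{2s}{(1+\eta)^{2j+2}}\sum_{|w|=j}\int\bigl(f\circ F_{w0}^{-1}-f\circ F_{w1}^{-1}\bigr)^2\\
&\le\frac{2s\|f\|_2^2}{(1+\eta)^{j+1}}.
\end{align*}
Thus $R=\alpha_\eps\sup_j\E h_j^2$ satisfies $\int R\le\alpha_\eps(1+2s/\eta)\|f\|_2^2\le2\|f\|_2^2$. Apply the inequality $\one_{\{h>0\}}\ge\theta h-\theta^2h^2$ to $h_j$ with $\theta=\alpha_\eps Me^{-T}$, and let $j\to\infty$:
$$u/\alpha_\eps\ge Me^{-T}f-M^2e^{-2T}R.$$
Put $n'=\lfloor T'/\eps\rfloor$ and $z_w=\min\{Me^{-T}f_{n'}(F_w^{-1}x),1\}$. Use the last inequality at the vertices of level $n$. The recursion is increasing and $1$-Lipschitz in each of these values, and $(1+\eta)^n\le e^T$, so
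\begin{equation}\label{lower}
\frac{\E|S|}{\alpha_\eps}\ge\int_Iv_n[z]\,dx-M\|f-f_{n'}\|_1-2M^2e^{-T}\|f\|_2^2.
\end{equation}
The values $z_w$ are determined by $\Tk_x$ up to level $n+n'$, so they converge jointly with the tree as $\eps\to0$. As $T'\to\infty$, their limits tend to $\min\{M\omega_w,1\}$. Now let $\eps\to0$, $T'\to\infty$, $T\to\infty$ and $M\to\infty$, in this order. By Fatou's lemma and Lemma~\ref{lem-yule}, the first term in (\ref{lower}) has lower limit at least $c(\alpha)$. By Proposition~\ref{prop-tail}, the other two terms tend to zero on average over $t$. We conclude that $\E|S|/\alpha_\eps\to c(\alpha)$ for most $t$.

{\it Concentration.} Let $j=\lceil3\log_2(1/\eta)\rceil$. The set $S$ is a union of $2^j$ translates of sets $\lam^jS^{(i)}$, where the $S^{(i)}$ are independent copies of $S$. Hence $|S|\le\Sigma:=\lam^j\sum_i|S^{(i)}|$. We have
$$\E(\Sigma-|S|)=\bigl((1+\eta)^j-1\bigr)\E|S|=o(\alpha_\eps),\qquad{\rm Var}\,\Sigma\le2^j\lam^{2j}=O(\eta^3)=o(\alpha_\eps^2),$$
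since $\alpha_\eps\ge\eta$. Therefore $\E\bigl||S|-\E|S|\bigr|=o(\alpha_\eps)$, which proves the first assertion. For $p=\frac12$ we have $\alpha=0$ and $\alpha_\eps\sim4\eta$, and the set of density one is obtained as for Theorem~\ref{th-bern}(i).
\end{proof}

\section{Further Directions}

We close with some questions that the method leaves open.

\smallskip

{\bf 1.} The set $\Lambda$ is not explicit. Does the exponential law hold along $\lam=(k+1)/(2k+1)$? Which other limit laws occur along exceptional sequences?

{\bf 2.} At $t=\sig^2/2$ the additive martingale vanishes and the derivative martingale takes its place. Does the latter describe biased Bernoulli convolutions at the entropy threshold, after a suitable normalization?

{\bf 3.} Self-affine tiles such as the twindragon have fractal boundaries. A perturbation of size $\eps$ should then create overlaps and gaps much larger than $\eps$, which nearly cancel. What replaces the formula $1-G/O$?

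{\bf 4.} For $p=\frac12$ and $\lam$ close to $\frac12$, how long is the longest interval in $S$? Our arguments concern almost every point, and give no information on this.

\end{document}
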